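\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\GK}{\operatorname{GK}}
\newcommand{\Tdeg}{\operatorname{Tdeg}}
\newcommand{\trdeg}{\operatorname{tr.deg}}
\newcommand{\aut}{\operatorname{Aut}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\HB}{\operatorname{H}}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\mm}{\mathbf{m}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}

\begin{document}

\title{A noetherian domain of non-integral GK-dimension}
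\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{GK-dimension, noetherian domains, birationally commutative algebras, elliptic curves, Weyl sums}
\subjclass[2020]{16P90, 16P40, 16S38, 14A22, 11G05}

\begin{abstract}
Over an arbitrary field, we construct a finitely presented noetherian domain of Gelfand--Kirillov dimension $31/2$. It contains a connected graded birationally commutative domain, generated in degree $1$, of the same dimension. This settles the question of whether the GK-dimension of a domain, when finite, must be an integer. The fractional part comes from square-root cancellation in quadratic Weyl sums, which occur as valuations at a degenerate fiber of a family of elliptic curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field. If a $k$-algebra $R$ is generated by a finite-dimensional subspace $W$ containing $1$, its Gelfand--Kirillov dimension is $\GK R=\limsup_n \log_n\dim_k W^n$. For a commutative domain this is the transcendence degree, and it is the usual substitute for dimension in noncommutative geometry. Every real number at least $2$ is the GK-dimension of some algebra \cite[Chapter 2]{KL}. However, the known algebras with fractional values have zero divisors, and it is an old question whether a domain can have finite non-integral GK-dimension; see for instance \cite[\S 4]{SV}. To our knowledge the same question has been open for noetherian algebras. The results in low dimension point towards integrality. Bergman excluded the interval $(1,2)$ for all algebras \cite[Theorem 2.5]{KL}, and Smoktunowicz \cite{Sm}, proving a conjecture of Artin and Stafford \cite{AS}, excluded $(2,3)$ for finitely generated connected graded domains.

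A natural testing ground is the class of \emph{birationally commutative} algebras. These are the $\mb N$-graded subalgebras of a skew Laurent ring $Q=K[t,t^{-1};\sigma]$, where $K/k$ is a finitely generated field extension and $\sigma\in\aut_k(K)$. One restricts attention to the \emph{big} subalgebras (Definition~\ref{big-def}), which see all of $K$. For $k$ algebraically closed and $\trdeg K/k=2$, Rogalski \cite{Ro} showed that their GK-dimension is $3$, $4$, $5$ or $\infty$. In this paper we show that integrality fails in higher transcendence degree. We write $f(n)\asymp g(n)$ if $f(n)/g(n)$ is bounded above and below by positive constants.

\begin{theorem}\label{main-thm}
Let $k$ be any field. There are a finitely generated field extension $K/k$ of transcendence degree $5$, an automorphism $\sigma\in\aut_k(K)$, and subalgebras $A\subseteq R\subseteq Q=K[t,t^{-1};\sigma]$ with the following properties.
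\begin{enumerate}
\item $A$ is a connected $\mb N$-graded domain, generated by finitely many elements of degree $1$, and $\dim_k A_n\asymp n^{29/2}$. In particular, $\GK A=31/2$.
\item $R$ is a finitely presented, left and right noetherian domain of finite global dimension, and $\GK R=31/2$.
\item Every big subalgebra of $Q$ has GK-dimension $31/2$, and the quotient division algebra of $Q$ has Gelfand--Kirillov transcendence degree $31/2$ over $k$.
\end{enumerate}
\end{theorem}

Adjoining central variables to $R$ gives finitely presented noetherian domains of GK-dimension $m+\frac12$ for every integer $m\ge 15$. Part (3) says that the fractional value is a birational invariant, so it cannot be removed by choosing a better subalgebra.

Earlier work shows where such an example cannot lie. Suppose that $\sigma$ comes from an automorphism of a projective model of $K$. Then big subalgebras grow like the twisted homogeneous coordinate rings of \cite{AV}, and their GK-dimension is an integer or infinite, by results of Keeler \cite[Theorem 6.1]{Ke} and Rogalski and Zhang \cite[Theorem 1.6]{RZ}. Lin, Oguiso and Zhang \cite{LOZ} identified this integer with one plus the polynomial volume growth of the automorphism; see \cite{HJ} for the current restrictions on its value. The result of \cite{Ro} covers all birational maps of surfaces, by way of the classification of Diller and Favre \cite{DF}. For birational maps in higher dimension, Hu \cite{Hu} recently proved that subexponential degree and volume growth are polynomially bounded. Our map has volume growth $n^{29/2}$ (Corollary~\ref{volume-cor}).

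The automorphism is easy to describe. Let $E$ be the elliptic curve $y^2+xy+\lambda y=x^3$ over $F=k(\lambda)$, and let $u=y^2/x^3$. Then $K$ is the function field of $E^3\times\mb G_m$, and $\sigma$ is induced by
\[
(P_0,P_1,P_2,z)\longmapsto (P_0+P_1,\ P_1+P_2,\ P_2,\ u(P_0)z).
\]
The $n$th iterate multiplies $z$ by the product of the values of $u$ at the points $P_0+sP_1+\binom s2P_2$ for $0\le s<n$. The zeros and poles of $u$ are torsion points. As a result, the cost of this product in the direction of $\lambda$ is governed by finitely many places of $F$. At $\lambda=0$, Tate's uniformization turns its valuation into a sum $\sum_{s<n}\psi(\theta_0+s\theta_1+\binom s2\theta_2)$, where $\psi$ is a function of mean zero on $\mb R/\mb Z$. Such a sum typically has size $\sqrt n$. Accordingly the exponent in Theorem~\ref{main-thm}(1) splits as
\[
29/2=1+12+3/2,
\]
with $1$ coming from the variable $z$, $12$ from Riemann--Roch on $E^3$, and $3/2$ from $n$ factors that each cost $\sqrt n$ in the direction of $\lambda$.

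We collect the facts that we need about $E$ in \S\ref{ell-sec}, and construct $R$ in \S\ref{ring-sec}. The upper bound on the growth is proved in \S\ref{upper-sec}, by averaging the product formula over torsion points. In \S\ref{weyl-sec} we bound Weyl sums from below on certain finite groups. The lower bound on the growth is proved in \S\ref{lower-sec}. There we follow Rogalski's idea \cite[\S 6]{Ro} of restricting to a curve, on which degrees control dimensions of products. In place of one generic curve we use on the order of $n^3$ modular curves at once. The theorem is assembled in \S\ref{final-sec}.

\section{Review of results on elliptic curves}\label{ell-sec}

The results of this section are specializations of classical theorems to one curve.

\begin{notation}
Let $p$ be the characteristic of $k$ if this is positive, and let $p=1$ otherwise. Put $F=k(\lambda)$ and $\delta=\lambda(1-27\lambda)$. Let $E/F$ be the elliptic curve
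\[
y^2+xy+\lambda y=x^3,
\]
with origin $O$. Its discriminant is $\lambda^2\delta$, and its $j$-invariant $(1-24\lambda)^3/(\lambda^2\delta)$ is nonconstant. Let $T=(0,0)$ and $u=y^2/x^3$.
\end{notation}

We have $\dv y=3(T)-3(O)$, so $T$ has order $3$, and $\dv x=(T)+(-T)-2(O)$. Negation fixes $x$ and sends $y$ to $-y-x-\lambda=-x^3/y$. Hence
\begin{equation}\label{u-eq}
\dv u=3(T)-3(-T),\qquad u(-P)=u(P)^{-1},\qquad u(O)=1.
\end{equation}

For the rest of this section $k$ is algebraically closed. A \emph{place} of $F$ is a point $v$ of $\mb P^1_k$, which we identify with its normalized valuation. We fix an extension of each $v$ to an algebraic closure $\overline F$. Let $\Theta\subseteq E(\overline F)$ be the set of nonzero torsion points of order prime to $3p$. These points are separable over $F$.

\begin{lemma}\label{bound-lem}
There are integers $c_v\ge0$, zero for all but finitely many places $v$, such that $v(g(P+T'))\ge -c_v$ whenever $P\in\Theta$, $T'\in\{O,T,-T\}$ and $g\in\{\lambda,\delta^{-1},x^{\pm1},y,u^{\pm1}\}$.
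\end{lemma}
\begin{proof}
Let $P'=P+T'$, and work over the completion of $F(P')$ at $v$. Some nonzero multiple of $P'$ has order prime to $p$, so $P'$ is not in the kernel of reduction \cite[VII.3.1]{Si1}. Its coordinates are therefore integral for a minimal Weierstrass equation, and hence for every integral one \cite[VII.1.3]{Si1}. Our equation is integral for $v\ne\infty$, and at $\infty$ it is integral in the coordinates $x/\lambda^2$, $y/\lambda^3$. This proves the assertion for $g=x,y$.

The map $P'\mapsto(P',P'+T,P'-T)$ is a closed immersion of $E\smallsetminus\{O,\pm T\}$ into $(E\smallsetminus\{O\})^3$. Thus each $g(P')$ is a fixed polynomial over $F$ in the coordinates of these three points, and the general case follows.
\end{proof}

Let $v_0$ be the place $\lambda=0$, and write $\mathrm e(\alpha)=\exp(2\pi\sqrt{-1}\,\alpha)$.

\begin{lemma}\label{tate-lem}
There are a homomorphism $\theta:E(\overline F)\to\mb R/\mb Z$ and a function
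\[
\psi(\alpha)=\sum_{m\neq0}\gamma_m\mathrm e(m\alpha),\qquad |\gamma_m|\le m^{-2},\quad\gamma_1\ne0,
\]
such that $\theta(E[\Delta])=\Delta^{-1}\mb Z/\mb Z$ for every $\Delta$ prime to $p$, and $v_0(u(P-T))=\psi(\theta(P))$ for all $P\in\Theta$.
\end{lemma}
\begin{proof}
At $v_0$ the equation of $E$ is minimal, and its reduction $y(y+x)=x^3$ has a split node at $(0,0)$. By Tate's uniformization \cite[Chapter V]{Si2}, the group of points of $E$ over $\overline{k((\lambda))}$ is $\overline{k((\lambda))}{}^\times/q^{\mb Z}$, where $v_0(q)=3$. Represent a point $P$ by an element $w$ with $0\le v_0(w)<3$, and put $\theta(P)=v_0(w)/3$ modulo $\mb Z$. Taking $w=q^{1/\Delta}$ gives the assertion about $E[\Delta]$. Since $T$ reduces to the node, $\tau=\theta(T)$ is nonzero, so $\tau=\pm1/3$.

Let $\beta(\alpha)=\sum_{m\ne0}\mathrm e(m\alpha)/(2\pi^2m^2)$ be the second periodic Bernoulli function. The N\'eron function of the divisor $(O)$ is
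\[
\mathfrak h(P)=\tfrac32\beta(\theta(P))+v_0(1-w)
\]
by \cite[VI.4.2]{Si2}. If $P$ is a nonzero torsion point, the last term vanishes, since either $v_0(w)>0$ or $w$ is a root of unity different from $1$. By \eqref{u-eq} and the defining properties of N\'eron functions \cite[Chapter 11, Theorem 1.1]{La}, the function $v_0(u(P))-3\mathfrak h(P-T)+3\mathfrak h(P+T)$ is constant. Evaluating at $O$ shows that it is zero. Since $-2T=T$, for $P\in\Theta$ we obtain
\[
v_0(u(P-T))=\tfrac92\bigl(\beta(\theta(P)+\tau)-\beta(\theta(P))\bigr).
\]
So we may take $\gamma_m=9(\mathrm e(m\tau)-1)/(4\pi^2m^2)$.
\end{proof}

\begin{lemma}\label{igusa-lem}
There is an integer $N_0\geq 1$ such that, for every $\Delta$ prime to $pN_0$, the points of $E$ of exact order $\Delta$ form a single Galois orbit over $F$.
\end{lemma}
\begin{proof}
Igusa \cite{Ig} proved that, for an elliptic curve over $k(j)$ with transcendental invariant $j$ and for every $\Delta$ prime to $p$, the Galois group of the $\Delta$-torsion maps onto $\operatorname{SL}_2(\mb Z/\Delta)/\{\pm1\}$. Our curve is isomorphic to such a curve over a finite extension of $k(j(E))$. So the image of Galois on $E[\Delta]$ has index at most $c$ in $\operatorname{SL}_2(\mb Z/\Delta)$, for some $c$ independent of $\Delta$. Take $N_0=c!$. The group $\operatorname{SL}_2(\mb Z/\Delta)$ is generated by elementary matrices of order $\Delta$, and these act trivially on any set with at most $c$ elements. Hence the image is the whole group, which is transitive on points of exact order $\Delta$.
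\end{proof}

Now let $X=E^3$. For $s\in\mb Z$ put $e_s=(1,s,s(s-1)/2)\in\mb Z^3$, and let
\[
\pi_s:X\to E,\qquad \pi_s(P_0,P_1,P_2)=P_0+sP_1+\tfrac{s(s-1)}2P_2
\]
be the corresponding homomorphism. Put $D_s=\pi_s^*(O)$. For a triple $\ii=(i_1,i_2,i_3)$ of integers with $i_1<i_2<i_3$, the map $(\pi_{i_1},\pi_{i_2},\pi_{i_3}):X\to E^3$ is an isogeny of degree $\Delta_\ii^2$, where
\[
\Delta_\ii=\det(e_{i_1},e_{i_2},e_{i_3})=\tfrac12(i_2-i_1)(i_3-i_2)(i_3-i_1).
\]
It is \'etale if $\Delta_\ii$ is prime to $p$, and an isomorphism if the three integers are consecutive.

\begin{lemma}\label{ample-lem}
Let $D=\sum_s\pi_s^*\mathfrak d_s$ be a finite sum, where $\mathfrak d_s$ is a divisor on $E$ of degree $m_s\in\mb Z$. Suppose that $\sum_s m_sf(s)^2>0$ for every nonzero real polynomial $f$ of degree at most $2$. Then $D$ is ample, $\HB^i(X,D)=0$ for $i>0$, and
\[
\dim_F\HB^0(X,D)=\sum_{i_1<i_2<i_3}m_{i_1}m_{i_2}m_{i_3}\Delta_\ii^2.
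\]
\end{lemma}
\begin{proof}
By the theorem of the cube, the numerical class of the pullback of $(O)$ under the homomorphism defined by $e\in\mb Z^3$ is a quadratic function of $e$. So the class of $D$ depends only on the symmetric matrix $\sum m_se_s^{\mathsf T}e_s$, and is linear in it. By hypothesis this matrix is positive definite. It is then a positive rational combination of three matrices $e^{\mathsf T}e$ with linearly independent $e\in\mb Z^3$. Thus $D$ is numerically the pullback of an ample $\mb Q$-divisor under an isogeny, and is ample. The vanishing and Riemann--Roch theorems \cite[\S16]{Mu} give $\HB^i(X,D)=0$ for $i>0$ and $\dim_F\HB^0(X,D)=(D^3)/6$. Finally, $D_s^2$ is numerically zero and $(D_{i_1}.D_{i_2}.D_{i_3})=\Delta_\ii^2$.
\end{proof}

\section{A noetherian skew Laurent ring}\label{ring-sec}

In this section $k$ is arbitrary, and $X$ and $\pi_s$ are defined by the same formulas as before. Write $x_s,y_s,u_s\in F(X)$ for the pullbacks of $x,y,u$ under $\pi_s$. The automorphism $(P_0,P_1,P_2)\mapsto(P_0+P_1,P_1+P_2,P_2)$ of $X$, followed by $\pi_s$, is $\pi_{s+1}$. It therefore induces an $F$-automorphism $\sigma$ of $F(X)$ with $\sigma(x_s)=x_{s+1}$ and $\sigma(y_s)=y_{s+1}$.

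\begin{definition}
Let $K=F(X)(z)$, where $z$ is an indeterminate, and extend $\sigma$ to $K$ by $\sigma(z)=u_0z$. Put $z_s=\sigma^s(z)$, so that $z_s=u_0u_1\cdots u_{s-1}z$ for $s\ge0$. Let $G$ be the $k$-span of
\[
1,\ \lambda,\ \delta^{-1},\ x_0,\ x_0^{-1},\ y_0,\ z,\ z^{-1}.
\]
Let $S\subseteq K$ be the $k$-algebra generated by the spaces $\sigma^s(G)$ for $s\in\mb Z$, and put
\[
R=S[t,t^{-1};\sigma]\subseteq Q=K[t,t^{-1};\sigma],\qquad\text{where } tf=\sigma(f)t.
\]
\end{definition}

The ring $S$ has fraction field $K$, and it contains every $u_s^{\pm1}$ because $u^{-1}=(y+x+\lambda)^2/x^3$. The algebra $R$ is generated by $G$, $t$ and $t^{-1}$.

\begin{proposition}\label{ring-prop}
The algebra $R$ is a finitely presented, left and right noetherian domain of global dimension at most $6$.
\end{proposition}
\begin{proof}
Let $\mc E$ be the elliptic curve over $k[\lambda,\delta^{-1}]$ defined by the equation of $E$. The complement $\mc E^\circ$ of the sections $O,T,-T$ has coordinate ring $k[\lambda,\delta^{-1},x^{\pm1},y]$. By an \emph{interval} we mean here a finite set $J$ of at least three consecutive integers. Let $S_J$ be the algebra generated by the $\sigma^s(G)$ with $s\in J$. The map $(\pi_s)_{s\in J}:\mc E^3\to\mc E^J$ between fiber powers is a closed immersion. Hence
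\[
\spec S_J=\Bigl(\bigcap_{s\in J}\pi_s^{-1}(\mc E^\circ)\Bigr)\times\mb G_m,
\]
where any $z_s$ with $s\in J$ can serve as the coordinate on $\mb G_m$. In particular, $S_J$ is smooth of dimension $5$ over $k$. If $J\subseteq J'$ are intervals, then $\spec S_{J'}\to\spec S_J$ is an open immersion. If $J$, $J'$ and $J\cap J'$ are intervals, then
\begin{equation}\label{glue-eq}
S_{J\cup J'}=S_J\otimes_{S_{J\cap J'}}S_{J'},
\end{equation}
since both sides describe the intersection of two open subsets.

For $J\supseteq[0,2]$, every ideal of $S_J$ is generated by its intersection with $S_{[0,2]}$, and every local ring of $S_J$ is a local ring of $S_{[0,2]}$. Both properties pass to the union $S$. So $S$ is a regular noetherian domain of dimension at most $5$. It follows that $R$ is a noetherian domain of global dimension at most $6$ \cite[1.4.5, 7.5.3]{MR}.

Let $R'$ be obtained from $S_{[0,3]}$ by freely adjoining an invertible element $t$, subject to the relations $tft^{-1}=\sigma(f)$ for $f$ in a finite generating set of $S_{[0,2]}$. This algebra is finitely presented. We construct an inverse to the natural map $R'\to R$. Define $\phi_a:S_{[a,a+3]}\to R'$ by $\phi_a(f)=t^a\sigma^{-a}(f)t^{-a}$. The maps $\phi_a$ and $\phi_{a+1}$ agree on $S_{[a+1,a+3]}$.

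For intervals $J\subseteq J'$ we have $f\otimes1=1\otimes f$ in $S_{J'}\otimes_{S_J}S_{J'}$. If $\phi:S_{J'}\to R'$ is a homomorphism and $r\in R'$ centralizes $\phi(S_J)$, then applying the well-defined map $f\otimes g\mapsto\phi(f)r\phi(g)$ shows that $r$ centralizes $\phi(S_{J'})$. Consequently the images of all the $\phi_a$ have the same centralizer. As each image is commutative, they commute with one another. By \eqref{glue-eq}, the $\phi_a$ extend to a homomorphism $\phi:S\to R'$. It satisfies $t\phi(f)t^{-1}=\phi(\sigma(f))$, and so extends to the required inverse $R\to R'$.
\end{proof}

Products of $k$-subspaces of $K$ will always mean $k$-spans of products. For a subspace $W\subseteq K$ we put
\[
W_{(n)}=W\sigma(W)\cdots\sigma^{n-1}(W),\qquad\text{so that}\quad (Wt)^n=W_{(n)}t^n.
\]
The extension $K/k$ is regular, and the fraction field of $K\otimes_k\overline k$ is the field given by the same construction over $\overline k$. Dimensions of subspaces are unchanged by this extension. We therefore assume in \S\S\ref{upper-sec}--\ref{lower-sec} that $k$ is algebraically closed.

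\section{The upper bound}\label{upper-sec}

To bound the dimension over $k$ of a space of functions on $X$, we bound its rank over $F$ and the order to which its elements can vanish along one fiber. The square root enters through the second bound.

\begin{proposition}\label{upper-prop}
There is a constant $C$ such that, for all $n\ge2$ and $m\ge1$,
\begin{enumerate}
\item $\dim_k(G_{(n)})^m\le Cm^5n^{29/2}$, and
\item $\dim_k\bigl(G+\sigma(G)+\dots+\sigma^{n-1}(G)\bigr)^n\le Cn^{29/2}\log n$.
\end{enumerate}
\end{proposition}
\begin{proof}
Each of the two spaces is the sum of the spaces $\sigma^{s_1}(G)\cdots\sigma^{s_L}(G)$, taken over a set $\Sigma$ of sequences $(s_1,\dots,s_L)$ of integers in $[0,n)$. In (1) we have $L=mn$, and $\Sigma$ has one element. In (2) we have $L=n$, and $\Sigma$ consists of all sequences. The space is contained in $\bigoplus_{|e|\le L}z^eW$, where $W\subseteq F(X)$ is the $k$-span of the products
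\[
g_1\cdots g_L,\qquad g_r\in\{1,\lambda,\delta^{-1},x_{s_r}^{\pm1},y_{s_r},(z_{s_r}/z)^{\pm1}\},\quad(s_1,\dots,s_L)\in\Sigma.
\]
The polar divisor of each $g_r$ on $X$ is at most $3\sum_{s=0}^{n-1}\pi_s^*((O)+(T)+(-T))$. By Lemma~\ref{ample-lem} (enlarging the sum to three terms if $n=2$),
\begin{equation}\label{rank-eq}
\dim_F FW=O(L^3n^9).
\end{equation}

Choose a finite place $w$ with $w(\delta)=0$ and $c_w=0$. Then $X$ extends to an abelian scheme $\mc X$ over the local ring of $w$. Let $\ord$ be the valuation of $F(X)$ given by its special fiber. It is nonnegative on $W$. Elements of $W$ of order at least $\mu$ that are independent over $k$ modulo elements of higher order are independent over $F$, because the residue field of $w$ is $k$. Hence
\begin{equation}\label{slope-eq}
\dim_kW\le\Bigl(1+\max_{0\ne f\in W}\ord f\Bigr)\dim_FFW.
\end{equation}

Fix $0\ne f\in W$ and put $\mu=\ord f$. Let $\ell>\max(n,3p)$ be a prime, and write $\mb E$ for the average over the $\ell^6$ points $\zeta\in X[\ell]$. For a place $v$ define functions on $X[\ell]$ by
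\[
Y_{v,s}(\zeta)=v(u_s(\zeta)),\qquad
\Phi_v=\max_{(s_1,\dots,s_L)\in\Sigma}\ \sum_{r=1}^L\ \Bigl|\sum_{0\le s<s_r}Y_{v,s}\Bigr|.
\]
By \eqref{u-eq} and Lemma~\ref{bound-lem} these are defined everywhere, and $|Y_{v,s}|\le c_v$. We claim that for $\ell$ sufficiently large,
\begin{equation}\label{product-eq}
\mu\le2\sum_v\bigl(Lc_v+\mb E\,\Phi_v\bigr).
\end{equation}

Let $\Omega$ be the set of $\zeta\in X[\ell]$ such that $\pi_s(\zeta)\ne O$ for $0\le s<n$ and $f(\zeta)\ne0$. By Lemma~\ref{bound-lem} and the ultrametric inequality,
\[
v(f(\zeta))\ge-Lc_v-\Phi_v(\zeta)\qquad\text{for all $\zeta\in\Omega$ and all $v$}.
\]
In particular $w(f(\zeta))\ge0$. If $\varpi$ is a uniformizer at $w$, then $\varpi^{-\mu}f$ is invertible on an open subset of $\mc X$ that meets the special fiber. So $\zeta\in\Omega$ and $w(f(\zeta))=\mu$ whenever the reduction of $\zeta$ avoids a certain proper closed subset of the special fiber, independent of $\ell$. Reduction is injective on $X[\ell]$, and the closed subset contains only $O(\ell^4)$ points killed by $\ell$. Indeed, the three $x$-coordinates map it into a hypersurface of $(\mb P^1)^3$, and a fixed hypersurface contains $O(b^2)$ points of a grid of side $b$. For large $\ell$, therefore, $w(f(\zeta))=\mu$ for at least $\ell^6/2$ points of $\Omega$. The set $\Omega$ is Galois stable and consists of separable points, so $\prod_{\zeta\in\Omega}f(\zeta)\in F^\times$. The sum of the valuations of this element is zero, which gives \eqref{product-eq}.

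It remains to estimate $\mb E\,\Phi_v$. Since $u(-P)=u(P)^{-1}$, the function $v\circ u$ has mean zero on $E[\ell]$. For distinct $s,s'\in[0,n)$, the homomorphism $(\pi_s,\pi_{s'}):X[\ell]\to E[\ell]^2$ is surjective, since $\ell\nmid s-s'$. Thus $\mb E(Y_{v,s}Y_{v,s'})=0$, and
\begin{equation}\label{orth-eq}
\mb E\Bigl(\sum_{s\in I}Y_{v,s}\Bigr)^2\le c_v^2|I|\qquad\text{for every set of integers } I\subseteq[0,n).
\end{equation}
In case (1), the Cauchy--Schwarz inequality gives $\mb E\,\Phi_v\le c_vL\sqrt n$.

In case (2) we use the dyadic argument of Rademacher and Menshov. Every $[0,s)$ is a disjoint union of dyadic intervals, at most one of each length. For a fixed length, the largest of the numbers $|\sum_{s\in I}Y_{v,s}|$ over dyadic $I\subseteq[0,n)$ is at most the square root of the sum of their squares. Its mean is at most $c_v\sqrt n$ by \eqref{orth-eq}. Hence $\mb E\,\Phi_v\le c_vL\sqrt n\,(1+\log_2n)$.

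Combining these estimates with \eqref{rank-eq}, \eqref{slope-eq} and \eqref{product-eq}, we find that $(2L+1)\dim_kW$ is $O(L^5n^{19/2})$ in case (1) and $O(L^5n^{19/2}\log n)$ in case (2).
\end{proof}

\begin{corollary}\label{upper-cor}
We have $\GK R\le31/2$. For every finite-dimensional subspace $W\subseteq S$ there is a constant $C_W$ such that $\dim_k(W_{(n)})^m\le C_Wm^5n^{29/2}$ for all $m,n\geq 1$.
\end{corollary}
\begin{proof}
The space $(G+kt+kt^{-1})^n$ is contained in $\bigoplus_{|e|\le n}(\sum_{|s|\le n}\sigma^s(G))^nt^e$. Applying $\sigma^n$ to the coefficients and using Proposition~\ref{upper-prop}(2), we see that its dimension is $O(n^{31/2}\log n)$. For the second assertion, choose $c$ with $\sigma^c(W)\subseteq(G_{(2c)})^c$. Then $\sigma^c(W_{(n)})\subseteq(G_{(n+2c)})^{2c^2}$, and Proposition~\ref{upper-prop}(1) applies.
\end{proof}

\section{Weyl sums on finite groups}\label{weyl-sec}

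We now show that there is no more cancellation than we used in the last section. This must be checked on finite groups whose order is only about $n^3$.

Call a triple $\ii=(i_1,i_2,i_3)$ of integers \emph{$n$-separated} if
\[
3n\le i_1<4n,\qquad 6n\le i_2<7n,\qquad 9n\le i_3<10n.
\]
Let $\Lambda_\ii\subseteq\mb Z^3$ be the lattice with basis $e_{i_1},e_{i_2},e_{i_3}$. The real coordinates of $e_s$ in this basis are the values at $s$ of the Lagrange interpolation polynomials for the nodes $i_1,i_2,i_3$. Therefore
\begin{equation}\label{lagrange-eq}
e_s=\alpha_1e_{i_1}+\alpha_2e_{i_2}+\alpha_3e_{i_3},\qquad \alpha_1+\alpha_2+\alpha_3=1,\quad|\alpha_j|\le31\qquad(0\le s\le11n).
\end{equation}
Let $H_\ii=\operatorname{Hom}(\mb Z^3/\Lambda_\ii,\mb R/\mb Z)$, and let $\psi$ be the function of Lemma~\ref{tate-lem}.

\begin{lemma}\label{weyl-lem}
There is a constant $0<\epsilon<1$ with the following property for all large $n$. If $\ii$ is $n$-separated and $I\subseteq[0,2n)$ is a set of $n$ integers, then the function
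\[
\Psi(\eta)=\sum_{r\in I}\psi(\eta(e_r))
\]
satisfies $|\Psi(\eta)|\ge\epsilon\sqrt n$ for at least $\epsilon|H_\ii|$ elements $\eta\in H_\ii$.
\end{lemma}
\begin{proof}
We compare second and fourth moments. Norms and inner products refer to the uniform probability measure on $H_\ii$, and all implied constants are absolute. For $m\ne0$ let $\Xi_m(\eta)=\sum_{r\in I}\mathrm e(m\eta(e_r))$, so that $\Psi=\sum\gamma_m\Xi_m$.

By orthogonality of characters, $\|\Xi_m\|_4^4$ is the number of $(r_1,\dots,r_4)\in I^4$ for which
\[
m(e_{r_1}+e_{r_2}-e_{r_3}-e_{r_4})\in\Lambda_\ii.
\]
By \eqref{lagrange-eq}, the coordinates of such a vector in the basis of $\Lambda_\ii$ are integers of size $O(|m|)$ with sum zero. So there are $O(m^2)$ possible vectors. The vector, together with $r_3$ and $r_4$, determines $r_1+r_2$ and $r_1^2+r_2^2$, which leaves at most two choices for $(r_1,r_2)$. Hence
\begin{equation}\label{fourth-eq}
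\|\Xi_m\|_4=O(|m|^{1/2}n^{1/2}),\qquad\text{and so}\qquad\|\Psi\|_4=O(n^{1/2}).
\end{equation}

Similarly, $\langle\Xi_m,\Xi_1\rangle$ counts the pairs $(r,r')\in I^2$ with $me_r-e_{r'}\in\Lambda_\ii$. The coordinates now have sum $m-1$, and again there are $O(m^2)$ possible vectors. The vector determines $a=mr-r'$ and $b=mr^2-r'^2$, and then
\[
(m-m^2)r^2+2mar=a^2+b.
\]
This equation has at most two solutions $r$, unless $m=1$ and $a=0$, that is, unless $m=1$ and $r=r'$. Thus $\langle\Xi_1,\Xi_1\rangle=n+O(1)$, and $\langle\Xi_m,\Xi_1\rangle=O(m^2)$ for $m\ne1$. We use these estimates for $|m|\le n^{2/3}$. For larger $|m|$ we use $\langle\Xi_m,\Xi_1\rangle=O(|m|^{1/2}n)$, which follows from \eqref{fourth-eq}. The result is
\[
\langle\Psi,\Xi_1\rangle=\gamma_1n+O(n^{2/3}).
\]
By the Cauchy--Schwarz inequality, $\|\Psi\|_2\ge|\gamma_1|\sqrt n/2$ for large $n$. By the Paley--Zygmund inequality, $|\Psi|^2\ge\|\Psi\|_2^2/2$ on a set of measure at least $\|\Psi\|_2^4/(4\|\Psi\|_4^4)$. In view of \eqref{fourth-eq}, this proves the lemma.
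\end{proof}

\section{The lower bound}\label{lower-sec}

A closed point of $X$ has as its residue field the function field of a curve over $k$. We will find on the order of $n^3$ closed points, and a space of functions whose image in each of their residue fields has dimension at least a constant times $n^{15/2}$. Multiplying by functions with prescribed poles then lets us add these contributions.

We begin with a variant of the argument used for curves in \cite[\S6]{Ro}.

\begin{lemma}\label{curve-lem}
Let $C$ be a nonsingular projective curve over $k$, let $\mathfrak d$ be an effective divisor on $C$, and let $W\subseteq\HB^0(C,\mathfrak d)$ be a subspace. If $h_0,\dots,h_{n-1}\in k(C)$ all have degree greater than $\deg\mathfrak d$, then
\[
\dim_k\Bigl(W\prod_{s=0}^{n-1}(k+kh_s)\Bigr)\ge(n+1)\dim_kW.
\]
\end{lemma}
\begin{proof}
Let $W'=W\prod_{s<r}(k+kh_s)$, which contains $W$. Choose $c\in k$ so that the divisor of zeros $\mathfrak z$ of $h_r-c$ avoids $\mathfrak d$ and the poles of all elements of $W'$. Then $W\cap(h_r-c)W'\subseteq\HB^0(C,\mathfrak d-\mathfrak z)=0$. So $\dim_kW'(k+kh_r)\ge\dim_kW'+\dim_kW$, and the lemma follows by induction.
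\end{proof}

To apply the lemma we need functions of small degree that span the residue field over $F$. We obtain them from a sparse set of indices. For an integer $M\ge3$, let $U$ be the $k$-span of the monomials $\prod_{s=0}^2x_s^{a_s}y_s^{b_s}$ with $a_s,b_s\geq 0$ and $2a_s+3b_s\le M$ for each $s$. Put
\[
U_\rho=U\prod_{r=1}^\rho(k+kx_{r^3}),\qquad Z_\ii=\bigcap_{j=1}^3\pi_{i_j}^{-1}(-T).
\]

\begin{lemma}\label{span-lem}
One can choose $M$, independently of $k$, so that the following holds for all large $n$. Let $\rho=\lfloor n^{1/3}\rfloor$, let $\ii$ be $n$-separated, and let $\xi$ be a closed point of $Z_\ii$ lying on no $D_s$ with $0\le s\le n$. Then the values at $\xi$ of the elements of $U_\rho$ span $F(\xi)$ over $F$.
\end{lemma}
\begin{proof}
Put $D^{(\rho)}=M(D_0+D_1+D_2)+2\sum_{r=1}^\rho D_{r^3}$ for any $\rho\geq 0$. On the space of real polynomials $g$ of degree at most $2$, the quadratic forms $\rho^{-1}\sum_{r=1}^{\rho}g((r/\rho)^3)^2$ converge to the positive definite form $\int_0^1g(\alpha^3)^2\,d\alpha$. Taking $g(\alpha)=f(\rho^3\alpha)$, we see that for all large $\rho$ and all nonzero $f$ of degree at most $2$,
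\begin{equation}\label{sparse-eq}
2\sum_{r=1}^\rho f(r^3)^2>3\max_{0\le s\le80\rho^3}f(s)^2.
\end{equation}
So $D^{(\rho)}-2D_{(\rho+1)^3}$ satisfies the hypothesis of Lemma~\ref{ample-lem} for all large $\rho$, whatever the value of $M$. Choose $M$ so that it does so for the finitely many remaining $\rho\ge0$ as well.

We claim that $FU_\rho=\HB^0(X,D^{(\rho)})$. For $\rho=0$ this is the K\"unneth formula, since $(\pi_0,\pi_1,\pi_2)$ is an isomorphism. Let $s=(\rho+1)^3$. The sections $1,x_s$ generate $\mc O(2D_s)$, so there is an exact sequence
\[
0\to\mc O(D^{(\rho)}-2D_s)\to\mc O(D^{(\rho)})^{\oplus2}\xrightarrow{(1,\,x_s)}\mc O(D^{(\rho+1)})\to0.
\]
The first sheaf has vanishing $\HB^1$, and the claim follows by induction.

Now let $\rho=\lfloor n^{1/3}\rfloor$, so that $10n\le80\rho^3$. The finite scheme $Z_\ii$ is a complete intersection of three divisors. Twist the Koszul resolution of its ideal sheaf by $D^{(\rho)}$. By \eqref{sparse-eq} and Lemma~\ref{ample-lem}, the terms have no higher cohomology. So $\HB^0(X,D^{(\rho)})$ maps onto the sections of $\mc O(D^{(\rho)})$ over $Z_\ii$, and hence onto $F(\xi)$.
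\end{proof}

Fix this $M$. With $\epsilon$ as in Lemma~\ref{weyl-lem}, fix also a multiple $N$ of $3pN_0$ such that the sum of $\ell^{-2}$ over the primes $\ell\nmid N$ is less than $\epsilon/2$.

\begin{definition}
An $n$-separated triple $\ii$ is \emph{admissible} if the gaps $a=i_2-i_1$ and $b=i_3-i_2$ are coprime and both congruent to $1$ modulo $2N$.
\end{definition}

\begin{lemma}\label{triple-lem}
For large $n$, the number of admissible triples is at least a positive constant times $n^3$, and each of them has the following properties.
\begin{enumerate}
\item $\Delta_\ii$ is prime to $N$ and at least $8n^3$, and $\mb Z^3/\Lambda_\ii$ is cyclic of order $\Delta_\ii$.
\item If $0\le s\le11n$ and $e_s\in\Lambda_\ii$, then $s\in\{i_1,i_2,i_3\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Any $i_2\in[25n/4,27n/4)$ and $a,b\in[11n/4,13n/4]$ give an $n$-separated triple. There are $(n/4N)^2+O(n)$ such pairs $(a,b)$ satisfying the congruences. A common prime factor $\ell$ is at most $4n$ and does not divide $N$. So the pairs that are not coprime number at most
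\[
\sum_{\ell\le4n,\ \ell\nmid N}\Bigl(\frac n{4N\ell}+1\Bigr)^2\le\frac12\Bigl(\frac n{4N}\Bigr)^2+O(n\log n).
\]
This proves the count.

(1) We have $\Delta_\ii=ab(a+b)/2\equiv1\pmod N$, and $a,b>2n$. Since $a$ and $b$ are coprime, projection to the first two coordinates maps $\Lambda_\ii$ onto $\mb Z^2$. Hence the quotient is generated by $(0,0,1)$.

(2) If $e_s\in\Lambda_\ii$, the numbers $\alpha_j$ in \eqref{lagrange-eq} are integers. They satisfy $s-i_2=\alpha_3b-\alpha_1a$ and $(s-i_2)^2=\alpha_1a^2+\alpha_3b^2$. Therefore
\[
(\alpha_1^2-\alpha_1)a^2-2\alpha_1\alpha_3ab+(\alpha_3^2-\alpha_3)b^2=0.
\]
By coprimality, $b$ divides $\alpha_1^2-\alpha_1$ and $a$ divides $\alpha_3^2-\alpha_3$. The $\alpha_j$ are bounded, so for large $n$ both numbers vanish, and then $\alpha_1\alpha_3=0$. Thus $(\alpha_1,\alpha_3)$ is $(1,0)$, $(0,0)$ or $(0,1)$, as required.
\end{proof}

Let $\ii$ be admissible and put $\Delta=\Delta_\ii$. Choose a surjection $\kappa:\mb Z^3\to\mb Z/\Delta$ with kernel $\Lambda_\ii$. For $P\in E[\Delta]$ let
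\[
\zeta_P=\bigl(\kappa(1,0,0)P-T,\ \kappa(0,1,0)P,\ \kappa(0,0,1)P\bigr)\in X(\overline F),
\qquad\text{so that}\quad \pi_s(\zeta_P)=\kappa(e_s)P-T.
\]
The map $P\mapsto\zeta_P$ is injective and Galois equivariant. By Lemma~\ref{igusa-lem}, the points $\zeta_P$ with $P$ of exact order $\Delta$ make up one closed point $\xi_\ii\in Z_\ii$, which is separable over $F$. By the choice of $N$, at most $\epsilon\Delta^2/2$ points of $E[\Delta]$ have smaller order. Hence $d=[F(\xi_\ii):F]$ satisfies $\Delta^2/2\le d\le\Delta^2$. For $P$ of exact order $\Delta$, Lemma~\ref{triple-lem}(2) gives
\begin{equation}\label{avoid-eq}
\kappa(e_s)P\in\Theta\qquad\text{for all } s\in[0,11n]\smallsetminus\{i_1,i_2,i_3\}.
\end{equation}
For these $s$, the functions $x_s$ and $y_s$ are regular at $\xi_\ii$, and $u_s$ is a unit there.

\begin{notation}
Put $\rho=\lfloor n^{1/3}\rfloor$ and $\nu=\lfloor\epsilon^2\sqrt n/8\rfloor$. Let $B$ be the space of polynomials in $k[\lambda]$ of degree less than $\nu$. Put
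\[
h_s=z_{s+n}/z_s=u_su_{s+1}\cdots u_{s+n-1},\qquad \mc W=BU_\rho\prod_{s=0}^{n-1}(k+kh_s)\subseteq F(X).
\]
\end{notation}

Only indices in $[0,2n)$ occur here, so the elements of $\mc W$ are regular at every $\xi_\ii$.

\begin{proposition}\label{curve-prop}
For large $n$ and admissible $\ii$, the image of $\mc W$ in $F(\xi_\ii)$ has dimension at least $\epsilon^2n^{15/2}$ over $k$.
\end{proposition}
\begin{proof}
Let $C$ be the nonsingular projective curve with function field $F(\xi_\ii)$, and let $\varphi:C\to\mb P^1$ be the map of degree $d$ given by $\lambda$. Let $g$ be regular at $\xi_\ii$ and let $v$ be a place of $F$. As $P$ runs over the points of exact order $\Delta$, the numbers $v(g(\zeta_P))$ are the orders of $g|_C$ at the points above $v$, each divided by the ramification index and repeated that many times.

By \eqref{avoid-eq} and Lemma~\ref{tate-lem}, for such $P$ and $0\le s<n$ we have
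\[
v_0(h_s(\zeta_P))=\sum_{r=s}^{s+n-1}\psi(\eta_P(e_r)),\qquad\text{where }\eta_P(e)=\kappa(e)\theta(P).
\]
The homomorphism $E[\Delta]\to H_\ii$ sending $P$ to $\eta_P$ is surjective. By Lemma~\ref{weyl-lem}, the sum has absolute value at least $\epsilon\sqrt n$ for at least $\epsilon\Delta^2$ points $P\in E[\Delta]$. At least $\epsilon\Delta^2/2$ of these have exact order $\Delta$. The degree of a rational function is half the total number of its zeros and poles, so
\[
\deg(h_s|_C)\ge\epsilon^2\sqrt n\,d/4.
\]

Let $W$ be the image of $BU_\rho$ in $k(C)$. By Lemma~\ref{span-lem}, the image of $U_\rho$ contains an $F$-basis of $k(C)$, so $\dim_kW\ge\nu d$. The space $U_\rho$ is spanned by products of at most $\rho+2M$ functions $x_s$, $y_s$. By \eqref{avoid-eq} and Lemma~\ref{bound-lem}, we have $W\subseteq\HB^0(C,\mathfrak d)$ for
\[
\mathfrak d=\varphi^*\Bigl(\nu\,(\infty)+(\rho+2M)\sum_vc_v\,(v)\Bigr).
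\]
The degree of $\mathfrak d$ is $(\nu+O(n^{1/3}))d$, which is less than $\epsilon^2\sqrt n\,d/4$ for large $n$. By Lemma~\ref{curve-lem}, the image of $\mc W$ has dimension at least $n\nu d$. Since $d\ge32n^6$, the proposition follows.
\end{proof}

\begin{definition}\label{A-def}
Let $V'=U+k\lambda+kz+kz^{-1}$ and $V=(V')^5\subseteq S$. Put
\[
A=k\langle Vt\rangle=\bigoplus_{n\ge0}V_{(n)}t^n\subseteq R.
\]
\end{definition}

This definition makes sense over any field. The space $V$ contains $1$ and generates $K$ as a field.

\begin{proposition}\label{lower-prop}
There is a constant $c>0$ such that $\dim_kV_{(n)}\ge cn^{29/2}$ for all $n\geq 1$.
\end{proposition}
\begin{proof}
The dimensions are nondecreasing, so it suffices to treat $V_{(11n)}$ for large $n$. Write $a_+=\max(a,0)$. For integers $i$ and $1\le m\le n$ put
\[
f_{i,m}=\frac{z_{i+1}z_{i+2}\cdots z_{i+m}}{z_{i-m+1}z_{i-m+2}\cdots z_i}=\prod_su_s^{(m-|s-i|)_+}.
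\]
For $\ii$ admissible and $\mm=(m_1,m_2,m_3)\in\{1,\dots,n\}^3$, put $f_{\ii,\mm}=\prod_{j=1}^3f_{i_j,m_j}$ and $|\mm|=m_1+m_2+m_3$. For each admissible $\ii$, use Proposition~\ref{curve-prop} to choose a subspace $\mc W_\ii\subseteq\mc W$ of dimension at least $\epsilon^2n^{15/2}$ on which evaluation at $\xi_\ii$ is injective.

We claim that the sum $\mc V=\sum_{\ii,\mm}f_{\ii,\mm}\mc W_\ii$ is direct. Suppose that $\sum f_{\ii',\mm'}g_{\ii',\mm'}=0$ is a nontrivial relation with $g_{\ii',\mm'}\in\mc W_{\ii'}$. Among the nonzero terms choose one, indexed by $(\ii,\mm)$, for which $\mu=|\mm|$ is largest. Let $w_j$ be the pullback under $\pi_{i_j}$ of a uniformizer of $E$ at $-T$. Since $(\pi_{i_1},\pi_{i_2},\pi_{i_3})$ is \'etale, $w_1,w_2,w_3$ form a regular system of parameters at $\xi_\ii$. There, $u_{i_j}$ is a unit times $w_j^{-3}$, and the other $u_s$ with $0\le s\le11n$ are units. So
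\[
f_{\ii',\mm'}=(\text{unit})\cdot\prod_{j=1}^3w_j^{-3(m_j'-|i_j-i_j'|)_+}.
\]
For a nonzero term of the relation, $\sum_j(m_j'-|i_j-i_j'|)_+\le\mu$, with equality exactly when $\ii'=\ii$ and $|\mm'|=\mu$. Multiply the relation by $(w_1w_2w_3)^{3\mu}$. All terms now lie in the $6\mu$th power of the maximal ideal. Take their images in degree $6\mu$ of the associated graded ring $F(\xi_\ii)[w_1,w_2,w_3]$. Only the terms with $\ii'=\ii$ and $|\mm'|=\mu$ survive, and they involve distinct monomials. Hence $g_{\ii,\mm}(\xi_\ii)=0$, contrary to the choice of $\mc W_\ii$. This proves the claim. By Lemma~\ref{triple-lem}, $\dim_k\mc V$ is at least a positive constant times $n^3\cdot n^3\cdot n^{15/2}=n^{27/2}$.

Put $\omega_e=z_0z_1\cdots z_{e-1}$. Each of the five spaces
\[
B,\qquad U_\rho,\qquad \omega_n\prod_{s=0}^{n-1}(k+kh_s)=\prod_{s=0}^{n-1}(kz_s+kz_{s+n}),\qquad kf_{\ii,\mm},\qquad k\omega_e\quad(0\le e<n)
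\]
is spanned by products that use each of $V',\sigma(V'),\dots,\sigma^{11n-1}(V')$ at most once. So each is contained in $V'_{(11n)}$. Since $V_{(11n)}=(V'_{(11n)})^5$, it contains $\omega_e\omega_n\mc V$ for $0\le e<n$. These $n$ spaces have distinct degrees in $z$, so $\dim_kV_{(11n)}\ge n\dim_k\mc V$.
\end{proof}

\section{Proof of the main theorem}\label{final-sec}

In this section $k$ is again arbitrary. The bounds already obtained prove the first two parts of Theorem~\ref{main-thm}. For the third we need two definitions, taken from \cite{RZ} and from \cite{GK,Zh} respectively, and a way to compare different generating spaces.

\begin{definition}\label{big-def}
An $\mb N$-graded subalgebra $A'\subseteq Q$ with finite-dimensional graded pieces is \emph{big} if, for some $r\ge1$ and some $0\ne a\in A'_r$, the space $A'_ra^{-1}$ generates $K$ as a field over $k$. If $A'$ is not finitely generated, $\GK A'$ is the supremum over its finitely generated subalgebras. The \emph{Gelfand--Kirillov transcendence degree} of a division algebra $\mc D$ over $k$ is
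\[
\Tdeg\mc D=\sup_W\ \inf_{0\ne b\in\mc D}\GK k\langle bW\rangle,
\]
where $W$ runs over the finite-dimensional subspaces of $\mc D$ containing $1$.
\end{definition}

The comparison rests on Lecouvey's linear form of Pl\"unnecke's inequality \cite{Le}. We include the short proof by the method of Petridis \cite{Pe}.

\begin{lemma}\label{plunnecke-lem}
If $Y,W\subseteq K$ are nonzero finite-dimensional subspaces with $\dim_kYW\le\alpha\dim_kY$, then $\dim_kW^m\le\alpha^m\dim_kY$ for all $m\ge1$.
\end{lemma}
\begin{proof}
Replace $Y$ by a nonzero subspace minimizing $\dim YW/\dim Y$, and $\alpha$ by this minimum. We show by induction on $\dim L$ that $\dim YWL\le\alpha\dim YL$ for every finite-dimensional $L\subseteq K$. Write $L=L'\oplus kc$ and let $Z=\{y\in Y: yc\in YL'\}$. Then $\dim YL=\dim YL'+\dim Y-\dim Z$, and $ZWc\subseteq YWL'\cap YWc$. So
\[
\dim YWL\le\dim YWL'+\dim YW-\dim ZW\le\alpha(\dim YL'+\dim Y-\dim Z),
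\]
as required. Taking for $L$ the successive powers of $W$ gives $\dim YW^m\le\alpha^m\dim Y$.
\end{proof}

\begin{lemma}\label{compare-lem}
Let $W\subseteq K$ be a finite-dimensional subspace that contains $1$ and generates $K$ as a field. Let $r\ne0$ be an integer, and put $d_n=\dim_k\prod_{s=0}^{n-1}\sigma^{rs}(W)$. Then $d_n=O(n^{29/2})$, and $\limsup_n\log_n(d_1+\dots+d_n)=31/2$.
\end{lemma}
\begin{proof}
Replacing $r$ by $-r$ changes the product by a power of $\sigma$, so assume $r>0$. Choose $0\ne g\in K$ with $gW\subseteq S$. Then $d_n\le\dim_k(k+gW)_{(rn)}=O(n^{29/2})$ by Corollary~\ref{upper-cor}. It follows that $d_{2n}\le2^{15}d_n$ for infinitely many $n$.

Choose $m\geq 1$ and $0\ne g'\in K$ with $g'V_{(r)}\subseteq W^m$. For $n$ as above, apply Lemma~\ref{plunnecke-lem} to $W'=\prod_{s=0}^{n-1}\sigma^{rs}(W)$ and $Y=\sigma^{rn}(W')$. This gives
\[
\dim_kV_{(rn)}\le\dim_k(W')^m\le2^{15m}d_n.
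\]
By Proposition~\ref{lower-prop}, there is $c>0$ such that $d_n\ge cn^{29/2}$ for infinitely many $n$. Since $d_n$ is nondecreasing, $d_1+\dots+d_{2n}\ge cn^{31/2}$ for these $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-thm}]
Take $K$, $\sigma$ and $R$ from \S\ref{ring-sec}, and $A$ from Definition~\ref{A-def}.

(1) By Corollary~\ref{upper-cor} and Proposition~\ref{lower-prop}, $\dim_kA_n=\dim_kV_{(n)}\asymp n^{29/2}$. Summing over $n$ gives $\GK A=31/2$.

(2) Since $A\subseteq R$, Corollary~\ref{upper-cor} gives $\GK R=31/2$. The other properties are in Proposition~\ref{ring-prop}.

(3) Let $A'$ be big, with $r$ and $a$ as in Definition~\ref{big-def}. The dimension of $(A'_r)^n$ is the number $d_n$ of Lemma~\ref{compare-lem} for $W=A'_ra^{-1}$. Hence $\GK A'\ge31/2$. Conversely, $A'_0=k$ because $k$ is algebraically closed in $K$. So every finitely generated subalgebra of $A'$ lies in $k\langle Wt\rangle$ for some $W$ as in Lemma~\ref{compare-lem}, and has GK-dimension at most $31/2$.

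Let $\mc D$ be the quotient division algebra of $Q$, which is also that of $R$. Every finite-dimensional $W\subseteq\mc D$ satisfies $bW\subseteq R$ for some $b\ne0$, so $\Tdeg\mc D\le31/2$. For the reverse inequality take $W=V+Vt$, and let $0\neq b\in\mc D$. Embed $\mc D$ in the skew Laurent series field $K((t;\sigma))$, and let $gt^r$ be the lowest term of $b$. Choose $e\in\{0,1\}$ with $r+e\ne0$. The elements of $(bVt^e)^n$ have $t$-adic order at least $n(r+e)$, and their terms of that degree form the space $(g\sigma^r(V)t^{r+e})^n$. Its dimension is the number $d_n$ of Lemma~\ref{compare-lem} for the space $\sigma^r(V)$ and the exponent $r+e$. Different $n$ give different degrees, so $\dim_k(k+bW)^n\ge d_1+\dots+d_n$. Hence $\GK k\langle bW\rangle\ge31/2$.
\end{proof}

The estimates also have a purely geometric consequence. Let $k$ be algebraically closed, and let $Y$ be the projective model of $K$ defined by the linear system $V$. Let $f:Y\dashrightarrow Y$ be the birational map that induces $\sigma$. The \emph{iterated graph} $\Gamma_n\subseteq Y^n$ is the closure of the image of $(\mathrm{id},f,\dots,f^{n-1})$, and we measure its degree in the Segre embedding. For an automorphism of a projective variety, this degree grows either exponentially or like an integral power of $n$ \cite{Ke,LOZ}.

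\begin{corollary}\label{volume-cor}
For the birational map $f$ of the fivefold $Y$, we have $\deg\Gamma_n\asymp n^{29/2}$.
\end{corollary}
\begin{proof}
The homogeneous coordinate ring of $\Gamma_n$ is $\bigoplus_m(V_{(n)})^m$. Letting $m\to\infty$ in Corollary~\ref{upper-cor} gives $\deg\Gamma_n=O(n^{29/2})$. The degree of a projective variety exceeds its codimension in its linear span, so $\deg\Gamma_n\ge\dim_kV_{(n)}-5$. Now apply Proposition~\ref{lower-prop}.
\end{proof}

We do not know whether a domain can have irrational GK-dimension, or how small a non-integral value can be. Also, $R$ is not connected graded, and we do not claim that $A$ is noetherian. So the theorem leaves open whether a connected graded noetherian algebra can have finite non-integral GK-dimension.

\begin{thebibliography}{LOZ}

\bibitem[AS]{AS} M. Artin and J. T. Stafford, \emph{Noncommutative graded domains with quadratic growth}, Invent. Math. \textbf{122} (1995), 231--276.

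\bibitem[AV]{AV} M. Artin and M. Van den Bergh, \emph{Twisted homogeneous coordinate rings}, J. Algebra \textbf{133} (1990), 249--271.

\bibitem[DF]{DF} J. Diller and C. Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. \textbf{123} (2001), 1135--1169.

\bibitem[GK]{GK} I. M. Gelfand and A. A. Kirillov, \emph{Sur les corps li\'es aux alg\`ebres enveloppantes des alg\`ebres de Lie}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{31} (1966), 5--19.

\bibitem[Hu]{Hu} F. Hu, \emph{Degree growth of rational and meromorphic self-maps}, arXiv:2610.18094.

\bibitem[HJ]{HJ} F. Hu and C. Jiang, \emph{A lower bound for polynomial volume growth of automorphisms of zero entropy}, arXiv:2604.21398.

\bibitem[Ig]{Ig} J. Igusa, \emph{Fibre systems of Jacobian varieties. III. Fibre systems of elliptic curves}, Amer. J. Math. \textbf{81} (1959), 453--476.

\bibitem[Ke]{Ke} D. S. Keeler, \emph{Criteria for $\sigma$-ampleness}, J. Amer. Math. Soc. \textbf{13} (2000), 517--532.

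\bibitem[KL]{KL} G. R. Krause and T. H. Lenagan, \emph{Growth of algebras and Gelfand--Kirillov dimension}, revised ed., Graduate Studies in Mathematics 22, Amer. Math. Soc., 2000.

\bibitem[La]{La} S. Lang, \emph{Fundamentals of Diophantine geometry}, Springer, 1983.

\bibitem[Le]{Le} C. Lecouvey, \emph{Pl\"unnecke and Kneser type theorems for dimension estimates}, Combinatorica \textbf{34} (2014), 331--358; arXiv:1109.0134.

\bibitem[LOZ]{LOZ} H.-Y. Lin, K. Oguiso and D.-Q. Zhang, \emph{Polynomial log-volume growth in slow dynamics and the GK-dimensions of twisted homogeneous coordinate rings}, arXiv:2104.03423.

\bibitem[MR]{MR} J. C. McConnell and J. C. Robson, \emph{Noncommutative Noetherian rings}, revised ed., Graduate Studies in Mathematics 30, Amer. Math. Soc., 2001.

\bibitem[Mu]{Mu} D. Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[Pe]{Pe} G. Petridis, \emph{New proofs of Pl\"unnecke-type estimates for product sets in groups}, Combinatorica \textbf{32} (2012), 721--733.

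\bibitem[Ro]{Ro} D. Rogalski, \emph{GK-dimension of birationally commutative surfaces}, Trans. Amer. Math. Soc. \textbf{361} (2009), 5921--5945; arXiv:0707.3643.

\bibitem[RZ]{RZ} D. Rogalski and J. J. Zhang, \emph{Canonical maps to twisted rings}, Math. Z. \textbf{259} (2008), 433--455.

\bibitem[Si1]{Si1} J. H. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Graduate Texts in Mathematics 106, Springer, 2009.

\bibitem[Si2]{Si2} J. H. Silverman, \emph{Advanced topics in the arithmetic of elliptic curves}, Graduate Texts in Mathematics 151, Springer, 1994.

\bibitem[Sm]{Sm} A. Smoktunowicz, \emph{There are no graded domains with GK dimension strictly between 2 and 3}, Invent. Math. \textbf{164} (2006), 635--640.

\bibitem[SV]{SV} J. T. Stafford and M. Van den Bergh, \emph{Noncommutative curves and noncommutative surfaces}, Bull. Amer. Math. Soc. \textbf{38} (2001), 171--216.

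\bibitem[Zh]{Zh} J. J. Zhang, \emph{On Gelfand--Kirillov transcendence degree}, Trans. Amer. Math. Soc. \textbf{348} (1996), 2867--2899.

\end{thebibliography}

\end{document}
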